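\documentclass{amsart}
\usepackage{amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\def\CO{\mathcal{O}} \def\CB{\mathcal{B}} \def\CE{\mathcal{E}} \def\CF{\mathcal{F}}
\def\Irr{\mathrm{Irr}} \def\Ind{\mathrm{Ind}} \def\Aut{\mathrm{Aut}} \def\Out{\mathrm{Out}}
\def\Br{\mathrm{Br}} \def\Mat{\mathrm{Mat}} \def\SL{\mathrm{SL}}
\def\bC{\mathbf{C}} \def\bH{\mathbf{H}} \def\bL{\mathbf{L}} \def\bM{\mathbf{M}}
\def\bT{\mathbf{T}} \def\bX{\mathbf{X}}
\newcommand{\pt}[1]{\par\smallskip\noindent #1}
\newcommand{\step}[1]{\par\medskip\noindent\emph{#1}}

\title{On height zero degrees and nilpotent blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
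We prove the conjecture of Malle and Navarro that a $p$-block of a finite group
is nilpotent if and only if its irreducible characters of height zero all have
the same degree. In particular, equality of these degrees forces the quotient of
the block algebra defined by the height zero characters to be symmetric. The
proof uses the classification of finite simple groups.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$ and a $p$-modular system $(K,\CO,k)$ with $k$ algebraically
closed and $K$ large enough for every group that occurs. Let $B$ be a block of a
finite group $G$, with defect group $P$, and let $\Irr_0(B)$ be the set of its
irreducible characters of height zero. Write $e(\chi)$ for the central idempotent
of $KG$ belonging to $\chi$, and put $e_0=\sum_{\chi\in\Irr_0(B)}e(\chi)$.
Kessar, Koshitani and Linckelmann \cite{KKL} showed that for $\chi\in\Irr_0(B)$
the quotient $\CO Ge(\chi)$ is symmetric precisely when $\chi$ lifts an
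irreducible Brauer character. Kessar, Linckelmann and Navarro \cite[\S1]{KLN}
raised the problem of recognising the structure of $B$ from the quotient $Be_0$.

If $B$ is nilpotent in the sense of Brou\'e and Puig \cite{BP1}, then
$B\cong\Mat_d(\CO P)$ for some $d$ by \cite{Pu1}. Hence
$Be_0\cong\Mat_d(\CO P/P')$, and all height zero characters have degree $d$.
Malle and Navarro \cite{MN} conjectured that this last, purely numerical,
property already characterises nilpotent blocks. We prove their conjecture for
all finite groups and all primes.

\begin{Theorem}\label{main}
A block $B$ of a finite group is nilpotent if and only if all characters in
$\Irr_0(B)$ have the same degree.
\end{Theorem}

Okuyama and Tsushima \cite{OT} treated blocks in which \emph{all} irreducible
characters have the same degree. Together with the half of Brauer's height zero
conjecture proved in \cite{KM1}, this gives \ref{main} for abelian defect groups.
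Malle and Navarro proved \ref{main} for principal blocks, for normal defect
groups, and for most blocks of quasi-simple groups. The quasi-simple case was
completed by Gramain \cite{Gr} and by Kessar and Malle \cite{KM1}. We know of no
earlier reduction of the conjecture to simple groups. The theorem has the
following immediate consequences.

\begin{Corollary}
The following are equivalent.
\pt{(i)} $K\otimes_\CO Be_0$ is a matrix algebra over a commutative algebra.
\pt{(ii)} $Be_0$ is a matrix algebra over $\CO P/P'$.
\pt{(iii)} $B$ is nilpotent.
\pt{}If they hold, then $Be_0$ is symmetric, and so is $\CO Ge(\chi)$ for every
$\chi\in\Irr_0(B)$.
\end{Corollary}

\begin{Corollary}
If all height zero characters of $B$ have degree $d$, then $B$ has one simple
module, and its character degrees, with multiplicities, are those of $P$
multiplied by $d$.
\end{Corollary}

The difficulty is that equality of height zero degrees does not pass to normal
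subgroups (see \S\ref{exsec}), and has no evident reason to pass to local
subgroups. Let $\nu(G)$ be the product of the orders of the nonabelian
composition factors of $G$. A \emph{minimal counterexample} is a nonnilpotent
block with equal height zero degrees for which the triple
$(\nu(G),\,|G:O_{p'}(Z(G))|,\,|G|)$ is lexicographically least. The first half
of the proof is the following result, which does not use the classification.

\begin{Proposition}\label{noOp}
In a minimal counterexample, $O_p(G)=1$ and $O_{p'}(G)=Z(G)$.
\end{Proposition}

This is proved in \S\ref{opsec}. There we turn the hypothesis into an
orthogonality relation between idempotents, which survives the Brauer
homomorphism. In \S\ref{compsec} we derive three restrictions on the block of a
component of $G$. In \S\ref{degsec} and \S\ref{proofsec} we show that no block of
a quasi-simple group satisfies them.

\section{Notation and basic facts}

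We say that a block has \emph{property} (E) if its height zero characters have a
common degree. We write $\chi^\circ$ for the restriction of $\chi$ to $p$-regular
elements, and use the same letter for a block and its idempotent. Our general
references are \cite{Lin,Nav}. If $B$ is nilpotent, then so are the blocks of
normalisers of $p$-subgroups which induce to $B$, and the blocks covered by $B$
in normal subgroups of $p$-power index. Nilpotency is unaffected by factoring out
a central subgroup, and by Morita equivalence over $\CO$ \cite[8.2]{Pu2}.

\begin{Lemma}\label{known}
Let $B$ be a block of $G$ with defect group $P$.
\pt{(i)} {\rm(\cite{OT})} If all characters in $\Irr(B)$ have the same degree, or
are all irreducible modulo $p$, then $B$ is nilpotent.
\pt{(ii)} {\rm(\cite[2.2, 4.4]{Mu})} Let $B$ cover a $G$-stable block $b$ of
$N\trianglelefteq G$. A character $\theta\in\Irr(b)$ lies under a member of
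$\Irr_0(B)$ if and only if $\theta$ has height zero and some $G$-conjugate of
$\theta$ extends to $NP$.
\pt{(iii)} {\rm(\cite[6.4]{Nav})} If $B=b^G$ for a block $b$ of a subgroup, $b$
has the same defect as $B$, and $\xi\in\Irr_0(b)$, then $\xi^G$ has a constituent
in $\Irr_0(B)$.
\end{Lemma}

Applying (ii) to a semidirect product shows that a $p$-group of automorphisms
which stabilises a block fixes one of its height zero characters. For central $V$
the argument of the next lemma is used in \cite{Sa}.

\begin{Lemma}\label{twist}
Let $V$ be a normal $p$-subgroup of $G$, and $w$ a $G$-stable linear character of
$V$. Then $B$ has a height zero character over $w$ if and only if $w$ extends to
$P$. In that case the height zero characters over $w$ and those over $1_V$ have
the same set of restrictions $\chi^\circ$.
\end{Lemma}

\begin{proof}
Necessity is \ref{known}(ii). Suppose that $w$ extends to $P$. Transfer an
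extension along a characteristic biset $\Omega$ of the fusion system $\CF$ of $B$
\cite[5.5]{BLO}. The result is an $\CF$-stable linear character of $P$. As $w$ is
$G$-stable, its restriction to $V$ is $w^{|\Omega|/|P|}$, and this exponent is
prime to $p$. So $w$ has an $\CF$-stable extension $\eta$. The permutation
$\chi\mapsto\eta*\chi$ of $\Irr(B)$ defined in \cite{BP2} preserves $\chi^\circ$
and multiplies the restriction to $V$ by $w$.
\end{proof}

\begin{Lemma}\label{stable}
In the situation of \ref{known}(ii), let $\theta\in\Irr_0(b)$ be $P$-stable. Then
some member of $\Irr(b)$ of degree $\theta(1)$ lies under a member of
$\Irr_0(B)$.
\end{Lemma}

\begin{proof}
There is a central extension of $NP$ by a $p$-group $Y$, pulled back from $NP/N$,
to which $\theta$ extends. The extension has height zero in the unique block
covering $b$. By \ref{twist} this block has a character of the same degree which
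is trivial on $Y$. This is a height zero character of $NP$, so it is irreducible
on $N$. Now apply \ref{known}(ii).
\end{proof}

Call two blocks \emph{similar} if they are Morita equivalent over $\CO$ by an
equivalence multiplying all degrees by one constant. Similarity preserves both
(E) and nilpotency. The theorems of Fong--Reynolds and K\"ulshammer--Puig
\cite{KP} give the following.

\begin{Lemma}\label{reduce}
Let $B$ cover the block $b$ of $N\trianglelefteq G$. Then $B$ is similar to a
block of the stabiliser $G_b$. If $b$ is $G$-stable and nilpotent with defect
group $D$, then $B$ is similar to a block of a central $p'$-extension of a group
$G_1$ such that $D\trianglelefteq G_1$ and $G_1/D\cong G/N$.
\end{Lemma}

Coprime linear groups have bases of size two \cite{HP}. We need such a base fixed
by a $p$-group, but only for nilpotent groups.

\begin{Lemma}\label{base}
Let $H=Q\rtimes S$, with $Q$ a nilpotent $p'$-group and $S$ a $p$-group, and let
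$X$ be a finite $\mathbb F_pH$-module. Then there are $w,w'\in X^S$ with
$Q_w\cap Q_{w'}=C_Q(X)$.
\end{Lemma}

\begin{proof}
We use induction on $\dim X$. By coprime action $C_Q(\mathrm{soc}\,X)=C_Q(X)$. So
we may assume that $X$ is simple and that $Q$ is faithful.

Suppose that $X$ is primitive. Then every abelian normal subgroup of $H$ inside
$Q$ is cyclic and acts freely on $X\setminus\{0\}$. By P.~Hall's theorem
\cite[III.13.10]{Hu}, $Q'$ is cyclic and $T=C_Q(Q')$ has index at most $2$ in
$Q$. Take $0\neq w\in X^S$. Then $T_w\cap Z(T)=1$, so $T_w$ is abelian. The
abelian group $T_wZ(T)$ is $S$-stable and contains $Q'$, so it is normal in $H$.
Hence $T_w=1$ and $|Q_w|\le2$. If $Q_w\ne1$, take $0\ne w'\in[X,Q_w]^S$.

Otherwise $X=\bigoplus_{i\in I}X_i$, where $|I|>1$ and $H$ permutes the summands
primitively. If $Q$ fixes each summand, add up the $S$-translates of a pair
obtained for $QS_i$ on one $X_i$. If not, let $Q_0$ be the kernel of $Q$ on $I$.
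Then $Q/Q_0$ is regular on $I$, and $S$ fixes a summand $X_0$. Induction gives a
pair $y=(w,w')$ for $Q_0S$ on $X_0$, and we may take $w\ne0$. The pair
$y'=(w,w+w')$ serves equally well. It is not $Q_0$-conjugate to $y$, because an
element taking $y$ to $y'$ has order divisible by $p$. By coprime action, for
each $i\neq0$ there is $q_i\in C_Q(S_i)$ with $q_iX_0=X_i$. Form the $S$-fixed
pair with component $y$ at $0$ whose components on each other $S$-orbit are the
translates of $q_iy'$, for a representative $i$. An element of $Q$ fixing this
pair stabilises $X_0$. So it lies in $Q_0$, and then it is trivial on every
$X_i$.
\end{proof}

\section{Proof of Proposition \ref{noOp}}\label{opsec}

From now on $B$ is a minimal counterexample, $d$ is its common height zero
degree, and $Z=O_{p'}(Z(G))$. The character $\zeta$ of $Z$ covered by $B$ is
faithful. The function $\nu$ does not increase on passing to subgroups or
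quotients. So \ref{reduce}, applied to $NZ$, gives:
\begin{equation}\label{prim}
\parbox{0.85\textwidth}{if $N\trianglelefteq G$, then the block of $N$ covered by
$B$ is $G$-stable, and if it is nilpotent then $N\le O_p(G)\times Z$.}
\end{equation}
In particular $O_{p'}(G)=Z$. Suppose that $U=O_p(G)\ne1$. Let $V\le U$ be a
minimal normal subgroup of $G$, and use bars for images modulo $V$.

Fix a maximal $B$-Brauer pair $(P,e)$. For $PC_G(P)\le H\le G$, let $B_H$ be the
block of $H$ having $(P,e)$ as a maximal Brauer pair. Let $\CB(H)$ be the
nonempty set of blocks of $\bar H$ with defect group $\bar P$ which are dominated
by $B_H$. For $z\in Z(kH)$ we have $\Br_{\bar P}(\bar z)=\overline{\Br_P(z)}$. So
a block of $\bar H$ lies in $\CB(H)$ exactly when it has a Brauer pair
$(\bar P,f)$ with $f\bar e\ne0$. Consequently, for $V\le R\trianglelefteq P$,
block induction maps $\CB(N_H(R))$ to $\CB(H)$, and it does so bijectively if
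$R=P$. Let $W$ be the set of characters of $V$ which extend to $P$.

\step{Step 1. The functions $\chi^\circ$ with $\chi\in\Irr_0(B_H)$ are exactly
the functions $\Ind_{H_w}^H\psi^\circ$, where $w\in W$ and $\psi$ is a height
zero character of a block in $\CB(H_w)$.}

Write $\chi=\xi^H$, with $\xi$ the Clifford correspondent over $w\in\Irr(V)$. The
block of $\xi$ induces to $B_H$, and its defect is at most that of $B_H$. So
$\chi$ has height zero if and only if the defects agree and $\xi$ has height
zero. Since $C_H(V)\le H_w$, a maximal Brauer pair of the block of $\xi$ is then
a maximal $B_H$-pair. After conjugation it is $(P,e)$. Now apply \ref{twist} to
$B_{H_w}$.

\step{Step 2. Let $w\in W$ and $\beta\in\CB(G_w)$. Then $\beta$ is nilpotent, and
$\beta g\beta=0$ in $k\bar G$ for all $g\in\bar G\setminus\bar G_w$.}

By Step 1 the height zero characters of $\beta$ have degree $d/|G:G_w|$. So
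$\beta$ is nilpotent by minimality. This includes the blocks in $\CB(G)$, whose
simple modules therefore have dimension $d$. Let $S$ be the simple
$\beta$-module. By Step 1, $\Ind S$ is the reduction of a height zero character
of $B$. It therefore has a composition factor $T$ of height zero. Then $T$ lies
in a block in $\CB(G)$, so $\dim T=d$ and $\Ind S=T$.

The projective covers $P_S$ and $P_T$ both have length $|\bar P|$, so
$\Ind P_S\cong P_T$. Their endomorphism algebras both have dimension $|\bar P|$.
As $k\bar G_w\beta$ is a sum of copies of $P_S$, it follows that
$\beta k\bar G\beta$ and $k\bar G_w\beta$ have the same dimension. This gives the
assertion.

\step{Step 3. The block $B$ has inertial index $1$. If $U<R\trianglelefteq P$,
then $B_{N_G(R)}$ is nilpotent.}

Let $V\le R\trianglelefteq P$ and $H=N_G(R)$. Take $w\in W$ and
$\beta_1\in\CB(H_w)$, and let $\beta\in\CB(G_w)$ be the induced block. Then
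$\beta_1$ is nilpotent and $\beta_1\Br_{\bar R}(\beta)=\beta_1$. For
$g\in\bar H\setminus\bar H_w$, apply $\Br_{\bar R}$ to the equation
$\beta\cdot{}^g\beta=0$. This gives $\beta_1g\beta_1=0$.

Thus, if $S_1$ is the simple $\beta_1$-module, then $\beta_1\Ind^{\bar H}S_1=S_1$.
Every nonzero submodule $Y$ of $\Ind^{\bar H}S_1$ has $\beta_1Y\ne0$, by
adjunction. So $\Ind^{\bar H}S_1$ is simple. By Step 1, all height zero
characters of $B_H$ are irreducible modulo $p$.

Take $R=P$. Then $B_H$ is Morita equivalent to a twisted group algebra of
$P\rtimes E$, where $E$ is the inertial quotient. Its height zero characters are
the characters of the corresponding block of $P/P'\rtimes E$. By \ref{known}(i)
we get $E=1$.

Now let $R>U$. The block of $N_H(P)$ determined by $(P,e)$ has inertial index
$1$, hence has one simple module. So $\CB(H)$ consists of a single block, which
is nilpotent. The reduction of any height zero character of $B_H$ is a simple
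module of this block. Thus $B_H$ has (E). As $H<G$, it is nilpotent.

\step{Step 4. We have $G=U\rtimes(Q\rtimes S)$, where $U$ is elementary abelian,
$S$ is a $p$-group, $Q$ is a $p'$-group containing $Z$, and $Q/Z$ is nilpotent
and faithful on $U$.}

Let $\CF$ be the fusion system of $B$. By \eqref{prim},
$\Aut_\CF(U)=G/C_G(U)$. Suppose that $R=UC_P(U)>U$. Every element of
$\Aut_\CF(U)$ extends to $R$, and $\Aut_\CF(R)$ is a $p$-group by Step 3. Then
$G/C_G(U)$ is a $p$-group, so $V$ is central. As the block in $\CB(G)$ is
nilpotent, so is $B$, a contradiction.

Hence $C_P(U)\le U$, and the block of $C_G(U)$ has a central defect group. By
\eqref{prim}, $C_G(U)=Z(U)\times Z$. So every subgroup containing $UZ$ has just
one block over $\zeta$. This block has maximal defect, and it is nilpotent only
if the subgroup is the product of a $p$-group with $Z$. In particular $P$ is a
Sylow subgroup of $G$. Step 3 shows that $P>U$ and that $N_G(R)=P\times Z$
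whenever $U<R\trianglelefteq P$.

Put $G_1=G/U$ and $P_1=P/U$, and let $u\in Z(P_1)$ have order $p$. Then
$C_{G_1}(u)=P_1\times Z$. By minimality $G_1$ has a nilpotent block over $\zeta$
with defect group $P_1$. If $Z(P_1)\le D\le P_1$, then $C_{G_1}(D)\le P_1\times Z$
has only one block over $\zeta$. So $N_{G_1}(D)/C_{G_1}(D)$ is a $p$-group. By
Alperin's fusion theorem and Frobenius' theorem, $G_1$ has a normal
$p$-complement $Q$. The element $u$ has no nontrivial fixed point on $Q/Z$, so
$Q/Z$ is nilpotent by Thompson's theorem.

Thus $G$ is $p$-solvable. Put $\Phi=U\cap\Phi(G)$. The Frattini argument gives
$O_{p'}(G/\Phi)=Z\Phi/\Phi$, so $G/\Phi$ also has only one block over $\zeta$. If
$\Phi\neq1$, this block is nilpotent by minimality. That forces $G=P\times Z$,
which is absurd. So $\Phi=1$. By Gasch\"utz's theorem $U$ is elementary abelian
and complemented.

\step{Step 5. Conclusion.}

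Write $X=\Irr(U)$ additively, and let $w\in X^S$. The group $Q_wS$ has an
irreducible character of $p'$-degree over $\zeta$. Combining it with $w$ and
inducing to $G$ gives a member of $\Irr_0(B)$. Hence $|Qw|\le d$. For $w=0$ the
character is irreducible on $Q$, so $d^2\le|Q:Z|$.

By \ref{base} there are $w,w'\in X^S$ with $Q_w\cap Q_{w'}=Z$. Then
$|Q:Z|\le|Qw|\,|Qw'|\le d^2$, so equality holds throughout. Therefore
$|Qw|=|Qw'|=d$, and $Q$ is transitive on $Qw\times Qw'$. So $Qw+Qw'$ is the orbit
of $w+w'\in X^S$, and has at most $d$ elements. It follows that $Qw$ is invariant
under translation by $qw'-w'$, for every $q\in Q$. As $|Qw|$ is prime to $p$,
these translations are zero. Hence $d=1$, $Q=Z$ and $G=P\times Z$. This
contradiction proves \ref{noOp}. \qed

\section{On the components of a minimal counterexample}\label{compsec}

By \ref{noOp}, $G$ has a component $L$. Its centre is a $p'$-group on which
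$\zeta$ is faithful. Let $N$ be the product of the $n$ conjugates of $L$, and let
$b$ be the block of $L$ under $B$. By \eqref{prim}, $b$ is not nilpotent. Put
\[ A=\Aut(L)_b,\qquad \Gamma=A/\mathrm{Inn}(L). \]
Identify each conjugate of $L$ with $L$ so that its block becomes $b$. Then $N$
is a central quotient of $L^n$, on which $G$ acts through $A\wr S_n$.

Call $\theta\in\Irr_0(b)$ \emph{admissible} if $|\Gamma:\Gamma_\theta|$ is prime
to $p$. For such $\theta$ we may choose the identifications, one $P$-orbit at a
time, so that $P$ acts through $A_\theta\wr S_n$. Then
$\Theta=\theta^{\otimes n}$ is a $P$-stable height zero character of $N$.

Blocks covered by nilpotent blocks were studied by Puig \cite{Pu3}. We remove
them using the duality for crossed products of \cite{CM}.

\begin{Proposition}\label{cover}
Let $L\trianglelefteq\tilde L$, with $\tilde L/L$ an abelian $p'$-group and
$Z(L)\le Z(\tilde L)$. Suppose that the action of $A$ extends to $\tilde L$, with
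$\mathrm{Inn}(L)$ acting by conjugation. Then no nilpotent block of $\tilde L$
covers $b$.
\end{Proposition}

\begin{proof}
Let $\tilde N$ be the quotient of $\tilde L^n$ by the kernel of $L^n\to N$. The
action of $G$ on $\tilde N$ yields a group $\tilde G=\tilde NG$ with
$\tilde N\cap G=N$. Identify the coset space $\tilde G/G$ with $T=\tilde N/N$.
Let $Y$ be the group of $|T|$-th roots of unity. Let $\Lambda$ be the group of
functions $t\mapsto y\tau(t)$ on $T$, with $y\in Y$ and $\tau\in\Irr(T)$. Form
$\hat G=\Lambda\rtimes\tilde G$.

Evaluation at $1$ is a linear character of the $p'$-group $\Lambda$, with
stabiliser $\Lambda\rtimes G$. So $B$ is similar to a block $\hat B$ of $\hat G$,
which covers the same block of $N$. The subgroup $Y\times\tilde N$ is normal in
$\hat G$. Its blocks over that block of $N$ differ only by linear characters. If
$b$ has a nilpotent cover, they are therefore all nilpotent. By \ref{reduce},
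$\hat B$ is then similar to a block of a group $G_1$ with
$\nu(G_1)\le\nu(G/N)<\nu(G)$. This contradicts minimality.
\end{proof}

\begin{Proposition}\label{divide}
If $\theta$ and $\theta'$ are admissible, then $\theta(1)$ divides
$|\Gamma|\,\theta'(1)$.
\end{Proposition}

\begin{proof}
Put $C=C_G(N)$. Choose a $P$-stable height zero character $\gamma$ in the block
of $C$ under $B$. Apply \ref{stable} to the character $\Theta\gamma$ of $NC$.
This gives $d=\theta(1)^n\gamma(1)m$, where $m$ divides $|G:NC|$ and hence
divides $|\Gamma|^nn!$. The same holds for $\theta'$. So for each prime $\ell$,
\[ n\,v_\ell(\theta(1)/\theta'(1))\le n\,v_\ell(|\Gamma|)+v_\ell(n!)
   <n\,(v_\ell(|\Gamma|)+1). \qedhere\]
\end{proof}

In a few cases we need a finer comparison. Its proof follows ideas of Dade
\cite{Da} and of Navarro and Sp\"ath \cite{NS}.

\begin{Proposition}\label{compare}
Suppose that $b$ is not principal and that $\Gamma$ has cyclic Sylow
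$p$-subgroups. Let $\theta,\theta'$ be admissible, with
$H=\Gamma_\theta\le\Gamma_{\theta'}$. Then $\theta(1)\le m\,\theta'(1)$ for an
integer $m$ with $m^2\le|H|$. If all Sylow subgroups of $H$ are cyclic, we may
take $m=1$.
\end{Proposition}

\begin{proof}
Congruences are modulo $J(\CO)$. Let $M$ be a $KL$-module affording $\theta$. It
is faithful. Let $\hat L$ consist of the elements of $\SL(M)$ which normalise $L$
and induce an element of $A_\theta$. Its centre $\hat Z$ consists of scalars, and
$\hat L/L\hat Z=H$. The centraliser $\mathcal C$ of $L$ in $\CO\hat L$ is
$H$-graded. Each $x\in\mathcal C$ acts on $M$ as a scalar $c(x)$.

Choose a projective representation $\mathcal P$ of $\hat L$ over $\CO$ which
extends $\theta'$ and has the same scalars on $\hat Z$ as $M$. Its factor set
$\omega$ is defined on $H$. By the hypothesis on Sylow $p$-subgroups, we may take
its values to be $p'$-roots of unity. For $x\in\mathcal C$ the matrix
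$\mathcal P(x)$ is a scalar $c'(x)$. In degree $1$ we have $c\equiv c'$, since
$\theta$ and $\theta'$ lie in one block.

If $x$ is homogeneous, then $x^{|H|}$ has degree $1$. So $c(x)$ is a unit exactly
when $c'(x)$ is. The degrees of such $x$ form a normal subgroup $H_0$ of $H$.
Multiplying by $x^{|H|-1}$ shows that the residue of $c'(x)/c(x)$ depends only on
the degree. Rescale $\mathcal P$ to make this residue $1$. Then $\mathcal P$ is a
representation on the preimage of $H_0$. It is compatible with conjugation by
$\hat L$, because $c$ is $\hat L$-invariant. Hence we may assume that $\omega$ is
inflated from $H/H_0$.

Tensor $\mathcal P$ with an irreducible projective representation of $H/H_0$ with
factor set $\omega^{-1}$ and degree $m$ prime to $p$. Such a representation
occurs in one induced from a Sylow $p$-subgroup. We have $m^2\le|H|$, and we can
take $m=1$ if all Sylow subgroups are cyclic. The result is an
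$\CO\hat L$-lattice $M'$ with character $m\theta'$ on $L$, on whose reduction
each $x\in\mathcal C$ acts as $c(x)$. Replace $M$ by a lattice too.

The group $\hat L\wr S_n$ acts on $M^{\otimes n}$ and on $M'^{\otimes n}$. Let
$x\in\CO[\hat L\wr S_n]$ centralise $L^n$ and be supported on one coset of $L^n$.
We claim that $x$ acts as the same scalar on the reductions of both lattices.
This is clear if the coset lies in $\hat L^n$. Otherwise both actions are zero.
Indeed, on each lattice $x$ acts as a scalar times an invertible operator. If one
of these scalars were a unit, a power of $xb^{\otimes n}$ would be a unit in the
centre of the block $b^{\otimes n}$. The coset would then act on this block by
inner automorphisms. But it permutes the factors nontrivially and
$|\Irr(b)|\ge2$, so it moves a character of the block.

As the Sylow $p$-subgroups of $\Gamma$ are cyclic, $\theta$ extends to
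$LN_P(L)$, and likewise for the other components. Tensor induction then extends
$\Theta$ to $NP$. By \ref{known}(ii) some $\chi\in\Irr_0(B)$ lies over $\Theta$.
Let $\xi$ be its Clifford correspondent.

Lift the automorphisms of $N$ induced by $G_\Theta$ to $\hat L\wr S_n$. This
makes $M^{\otimes n}$ and $M'^{\otimes n}$ projective representations of
$G_\Theta$ with the same factor set. The character $\xi$ is afforded by
$M^{\otimes n}\otimes\mathcal Q$, where $\mathcal Q$ is a projective
representation of $G_\Theta/N$ over $\CO$. Let $\xi'$ be the character of
$M'^{\otimes n}\otimes\mathcal Q$. Split a central element of $\CO G_\Theta$ along
the cosets of $N$ and use the claim. This shows that all constituents of $\xi'$
lie in the block of $\xi$. Since $\xi'(1)_p=\xi(1)_p$, one of them has height
zero. By \ref{known}(iii),
\[ d\le|G:G_\Theta|\,\xi'(1)=d\,\bigl(m\theta'(1)/\theta(1)\bigr)^n. \qedhere\]
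\end{proof}

\section{On unipotent characters and spin characters}\label{degsec}

The two lemmas in this section sharpen degree comparisons made in \cite{MN} and
\cite{Gr}.

\begin{Lemma}\label{unip}
Let $\bH$ be a simple algebraic group of adjoint type in characteristic $r\ne p$,
with a Frobenius map $F$ defining it over $\mathbb F_Q$. Let $c$ be a unipotent
block of $\bH^F$ of positive defect. Then $c$ contains unipotent characters
$\psi_-$, $\psi_+$ of height zero, fixed by all $p$-elements of $\Aut(\bH^F)_c$,
with the following property. Either $\psi_+(1)_r\ge Q^2\psi_-(1)_r$, or $\bH$ has
type $A_1$ and $\psi_-$, $\psi_+$ are the trivial and Steinberg characters.
\end{Lemma}

\begin{proof}
Let $e$ be the order of $Q$ modulo $p$, or modulo $4$ if $p=2$. The block $c$
contains the $e$-Harish-Chandra series of an $e$-cuspidal pair $(\bL,\lambda)$,
where $\bL\ne\bH$ and $\lambda$ has central defect. The members of this series
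are labelled by the characters of the relative Weyl group $W$. Those with labels
of $p'$-degree have height zero. For these facts see \cite[3.2, 5.24]{BMM},
\cite[Ch.~22]{CE} and \cite{En}.

If $\bL$ is a torus, the series contains the trivial and Steinberg characters,
and we take these. This covers classical types for $p=2$, type $D_4$ for $p=3$,
and types $G_2$ and ${}^3D_4$. In all other cases $p$-automorphisms fix every
unipotent character \cite[2.5]{Ma2}. So assume that $\bL$ is not a torus. Write
$a(\psi)$ for the order at $0$ of the degree polynomial of $\psi$. Degree
formulae and tables are in \cite[Ch.~13]{Ca}.

\step{Types $A$ and ${}^2A$.} The series consists of the partitions obtained from
a nonempty core by adding hooks of total length $v\ge2$. Add all $v$ nodes to the
first row to get $\psi_-$, and to the first column to get $\psi_+$. Both have
linear labels, and $a(\psi_+)-a(\psi_-)\ge\binom v2+v\ge3$. Here
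$\psi(1)_r=Q^{a(\psi)}$.

\step{Other classical types.} The series consists of the symbols obtained from a
core by adding hooks, or cohooks, of total length $v\geq1$. Let $h$ be the least
integer which is not in both rows of the core, shifted so that $h\ge v$. Let $j$
be the number of entries which are at least $h$. As $\bL$ is not a torus, we have
$j\ge1$, and $j\ge3$ if $v=1$.

For $\psi_-$, raise a largest entry by $v$. For $\psi_+$, raise an entry $h-v$ to
$h$. Rows are changed as the cohooks require. Both characters have linear labels.
Up to a constant, $a$ is the sum of $\min(z,z')$ over pairs of entries. So
$a(\psi_+)-a(\psi_-)=v(v-1+j)\ge3$. Each move keeps the number of unrepeated
entries or raises it by $2$. Hence the powers of $2$ in the denominators of the
two degrees differ by a factor of at most $2$. The ratio of $r$-parts is thus at
least $Q^3/2\ge Q^2$.

\step{Exceptional types.} For $e=1$ take the trivial and sign characters of $W$.
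The ratio of the two degrees is $Q^l$, where $l$ is the weighted length of the
longest element in the Hecke algebra of the series. The possible values are
$l=9,12,15,27,30,60$. The case $e=2$ follows by Ennola duality.

Let $e\ge3$. Then $p\nmid|W|$ by \cite[Tables 1, 2]{BMM}, so the whole series has
height zero. Let $D$ be Alvis--Curtis duality, taken up to sign, and put
$\alpha(\psi)=a(\psi)+a(D\psi)$. The degree of $R_\bL^\bH(\lambda)$ shows that
some constituent $\psi_-$ has $a(\psi_-)\le a(\lambda)$. Dually, some constituent
$\psi_+$ has $a(D\psi_+)\le a(D\lambda)$. Thus
\[ a(\psi_+)-a(\psi_-)\ge\alpha(\psi_+)-\alpha(\lambda). \]
In types $F_4$, $E_6$, $E_7$, $E_8$ the least value of $\alpha$ is $8$, $14$,
$22$, $32$ respectively. Also $\alpha(\lambda)$ is at most the number of positive
roots of $\bL$. This makes the right side at least $5$, except for the Levi types
$B_2\subset F_4$, ${}^3D_4\subset E_6$, $D_6\subset E_8$ and $E_6\subset E_8$.
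There the $e$-cuspidal characters have $\alpha(\lambda)\le2,6,26,16$
respectively, so the same bound holds. The denominators of the degree polynomials
have $r$-part at most $Q^3$, and the result follows.
\end{proof}

\begin{Lemma}\label{sym}
A block of $S_n$ of weight $w\ge2$ does not have {\rm(E)}. For odd $p$, neither
does a spin block of a double cover of $S_n$ of weight $w\ge2$.
\end{Lemma}

\begin{proof}
We use the hook and bar formulae \cite{Ol}. Put $v=pw$. For $S_n$, let $x_j$ be
the last bead on runner $j$ of the core, and put $F(z)=\prod_j(z-x_j)$. Moving
$x=x_j$ to $x+v$ gives a height zero character. The move multiplies the hook
product by $v\,\Pi(x)$, where
\[ \Pi(x)=|F'(x)|\prod_{i=1}^{w-1}|F(x+ip)|. \]
If $x>x'$ are the two largest $x_j$, comparing factors gives $\Pi(x)>\Pi(x')$.

A spin character labelled by a strict partition $\mu$ with $l$ parts has degree
$2^{\lfloor(n-l)/2\rfloor}n!/\bar h(\mu)$, where $\bar h(\mu)$ is the product of
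the bar lengths. Let $\gamma$ be the bar core. If $\gamma$ is empty, then $(v)$
and $(v-1,1)$ have height zero, and the ratio of their bar products is $v-2>2$.

Suppose that $\gamma$ is not empty. Consider the set consisting of the parts of
$\gamma$ and the negatives of the positive integers which are not parts. For
$j\not\equiv0\pmod p$ let $x_j$ be its largest element congruent to $j$, so that
$x_{-j}=-x_j-p$. Put $x_0=-p$, and define $F$ and $\Pi$ as before. The function
$\Phi(z)=\frac1{z!}\prod_{y\in\gamma}\frac{z-y}{z+y}$ satisfies
$\Phi(z)=F(z)\Phi(z+p)$. It follows that replacing a part $x=x_j$ by $x+v$, or
adjoining a part $v$, multiplies $\bar h(\gamma)$ by
\[ \frac{2xv}{2x+v}\,\Pi(x)\qquad\text{or}\qquad\prod_{i=0}^{w-1}|F(ip)|, \]
respectively. Both operations give height zero characters.

If two of the $x_j$ are positive, the two largest give partitions of equal length
with different bar products. If only $x=x_j$ is positive, divide the first
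expression by the second. The roots $x$, $-p$, $-x-p$ of $F$, together with the
factor $2xv/(2x+v)$, contribute $2\prod_{i=1}^{w-1}(2x+ip)/|ip-x|>2$. Every other
root contributes more than $1$. So in each case we obtain two different degrees.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofsec}

We keep the notation of \S\ref{compsec}, and obtain a contradiction for each
quasi-simple group $L$. Facts about individual groups are taken from \cite{At}
and \cite[\S5.3, \S6.1]{GLS}.

\subsection{Principal blocks}
If $b$ is principal, then $L$ is simple and $1_L$ is admissible. Since $p$
divides $\sum_{\theta\in\Irr(b)}\theta(1)^2$, a Sylow $p$-subgroup of $\Gamma$
fixes some nontrivial $\theta\in\Irr(b)$ of $p'$-degree. By \ref{divide},
$\theta(1)$ divides $|\Out(L)|$. But every nontrivial character degree of a
nonabelian simple group exceeds $|\Out(L)|$, by \cite{LS} and \cite{At}. From now
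on $b$ is not principal.

In \S\S\ref{defsec} and \ref{crosssec}, $L=X/Z_0$, where $X=\bX^F$, the group
$\bX$ is simple and simply connected, and $F$ is a Frobenius map over
$\mathbb F_q$ with $q=r^f$. We fix a Sylow $p$-subgroup $S$ of $A$.

\subsection{Defining characteristic}\label{defsec}
Let $r=p$. By \cite{Hum}, $b$ consists of all characters over a nontrivial
character $\zeta$ of $Z(X)$. Let $\bT$ be an $F$-stable maximal torus whose
$X$-class is stable under automorphisms. The number of characters $\vartheta$ of
$\bT^F$ over $\zeta$ is prime to $p$, so $S$ fixes the class of some pair
$(\bT,\vartheta)$. Let $1\ne s\in\bT^{*F}$ be dual to $\vartheta$. The number of
semisimple characters in $\CE(X,s)$ is prime to $p$. So one of them is
admissible, and its degree is $|\bX^{*F}:C_{\bX^*}(s)^F|_{p'}$.

For $X=\SL_2(q)$ this gives admissible degrees $q+1$ or $(q+1)/2$, and $q-1$ or
$(q-1)/2$. By \ref{divide}, the coprime integers $(q\pm1)/2$ both divide $4f$.
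This is impossible for $q\ge5$.

Otherwise let $h\ge3$ be the Coxeter number. Put $\epsilon=-1$ in types ${}^2A$
and ${}^2E_6$, and $\epsilon=1$ in untwisted types. By Zsigmondy's theorem there
is a prime $\ell\nmid|\Out(L)|$ modulo which $\epsilon q$ has order $h$. The only
exception to that theorem with $Z(X)\neq1$ is $\SL_3(4)$, where $\ell=7$ will do.
A torus containing a Sylow $\ell$-subgroup gives an admissible degree prime to
$\ell$.

Next take $\bT$ such that $F$ acts as $\epsilon q$ on its character group. The
order of $C^\circ_{\bX^*}(s)^F$ is then, up to sign and a power of $q$, a product
of factors $(\epsilon q)^i-1$ with $i<h$. So we get an admissible degree
divisible by $\ell$, contrary to \ref{divide}.

In type ${}^2D_m$ argue in the same way, with $q$ of order $2m$ modulo $\ell$ and
with a maximally split second torus. Then $C^\circ_{\bX^*}(s)$ has
$\mathbb F_q$-rank $m-1$, whereas a proper centraliser of order divisible by
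$\ell$ has $\mathbb F_q$-rank at most $m/2$.

\subsection{Nondefining characteristic}\label{crosssec}
Let $r\ne p$. Choose a regular embedding $\bX\le\tilde\bX$ such that $\Aut(X)$
acts on $\tilde X=\tilde\bX^F$ (see \cite[\S2]{MS}). The number of blocks of
$\tilde X$ over $b$ is prime to $p$, so one of them, $\tilde b$, is $S$-stable.
Let $X_1/X$ be the $p'$-part of $\tilde X/X$. Applying \ref{cover} to $X_1/Z_0$
shows that $\tilde b$ is not nilpotent.

We use the Jordan decomposition of Digne and Michel \cite[7.1]{DM}. It is
compatible with linear characters, and with automorphisms by \cite[3.1]{CS}. Let
$s$ be a semisimple $p'$-element with
$\Irr(\tilde b)\subseteq\CE_p(\tilde X,s)$. Choose an $S$-stable
$\chi\in\Irr_0(\tilde b)$ which is trivial on $Z(\tilde X)_p$, and choose it in
$\CE(\tilde X,s)$ if possible. Let $(st,\psi)$ be its label. Here $t$ is a
$p$-element commuting with $s$, and $\psi$ is a unipotent character of $\bC^F$,
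where $\bC=C_{\tilde\bX^*}(st)$.

\step{Step 1. The character $\psi$ has positive defect as a character of
$(\bC/Z(\bC))^F$.}

Suppose not. Then $\psi$ has defect zero on $[\bC,\bC]^F$ and is trivial on its
centre. So $Z([\bC,\bC])^F$ is a $p'$-group, whence $t\in Z^\circ(\bC)$. Let
$\bM$ be a Levi subgroup dual to $C_{\tilde\bX^*}(Z^\circ(\bC))\geq\bC$. Then
$\chi=\pm R_\bM^{\tilde\bX}(\hat t\eta)$, where $\eta\in\CE(\bM^F,s)$ has central
defect.

The virtual character $R_\bM^{\tilde\bX}(\eta)$ agrees with $\pm\chi$ on
$p$-regular elements. It is $S$-stable, since $\chi$ determines $(\bM,\eta)$ up
to conjugacy. (Lusztig induction is independent of the parabolic subgroup if
$q>2$ or $\bX$ has type $D_4$ \cite{BM}. In the other cases $S$ acts by inner
automorphisms of $\tilde X$.) So it has an $S$-stable constituent in
$\Irr_0(\tilde b)\cap\CE(\tilde X,s)$. By the choice of $\chi$ we have $t=1$. By
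\cite{BR}, $\tilde b$ is then Morita equivalent to the block of $\eta$, which is
nilpotent. This is a contradiction.

\step{Step 2. Two admissible characters.}

Write $\psi$ as a product over the $F$-orbits of simple factors of $\bC$. On each
factor where $\psi$ has positive defect, replace it by the characters $\psi_\pm$
of \ref{unip}. Do this for one factor in each $S$-orbit and transport the choice
by $S$. We obtain $S$-stable characters $\chi_\pm\in\CE(\tilde X,st)$ with
$\chi_\pm(1)_p\le\chi(1)_p$. Their labels lie in the block of $\psi$.

By \cite[Theorem 1]{KM2}, the characters in $\CE(\tilde X,st)$ whose labels lie
in one unipotent block of $\bC^F$ lie in one block of $\tilde X$, with one
proviso. If $X=E_8(q)$ and $q\equiv-1\pmod p$, they may only be known to lie in a
union of two \emph{twin} blocks. These belong to $2$-cuspidal pairs
$(\bL,\lambda)$, $(\bL,\lambda')$ whose unipotent labels are either
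${}^2E_6[\theta^{\pm1}]$, or $\phi_{512,11}$ and $\phi_{512,12}$. For $st=1$ there
is no ambiguity.

In the first case complex conjugation interchanges the twins, so we may replace
either of $\chi_\pm$ by its conjugate. In the second case $p$ is odd. By Step 1,
$\bC$ has type $E_7A_1$ and $t=1$, and $S$ fixes $\CE(X,s)$ pointwise. Let
$\tilde b$ belong to $(\bL,\lambda)$. The virtual character $R_\bL^\bX(\lambda)$
has norm $2$ and lies in $\tilde b$. Its uniform projection is that of
$\pm(\chi_--\chi_+)$. As $\chi_-$ and $\chi_+$ lie in different families, its two
constituents have degrees $\chi_\pm(1)$, and we use these instead.

So in all cases $\chi_\pm\in\Irr_0(\tilde b)$. The constituents of
$\chi_\pm|_X$ in $b$ have height zero, and their number is prime to $p$, by
\ref{known}(ii) applied in $\tilde X_b$. Hence they are admissible. Choose one of
each, and call them $\theta_\pm$. The $r$-parts of $\theta_\pm(1)$ and
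$\chi_\pm(1)$ agree.

\step{Step 3. Conclusion.}

We have $|\Out(L)|_r\le rf_r\le q$. The equality $|\Out(L)|_r=q$ requires
$q\in\{2,4\}$, or $q=3$ and $\bX$ of type $D_4$. So \ref{unip} contradicts
\ref{divide}, unless $q$ is one of these values and the only factor of positive
defect is a single $A_1(q)$. In that case $p\mid q^2-1$ and
$\chi_+(1)=q\chi_-(1)$.

If $X=D_4(3)$, then $p=2$ and $\bC$ has type $A_1$. The order of
$(Z(\bC)/Z(\tilde\bX^*))^F$ is a product of three factors $3\pm1$. So $s$ is
central and $b$ is principal, which was excluded. In the remaining cases
$\Out(L)$ is a subgroup of
\[ S_3\ \ (q=2),\qquad C_3\ \ (q=3),\qquad
   S_3\times C_2\ \text{ or }\ C_5\rtimes C_4\ \ (q=4). \]

The characters $\psi_\pm$ are the only unipotent characters in their block.
Hence an automorphism followed by multiplication with a linear character fixes
$\chi_+$ if and only if it fixes $\chi_-$. It follows that
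$\theta_+(1)=q\theta_-(1)$. It also follows that the two sets of constituents in
$b$ have the same stabiliser $\Gamma_0$ in $\Gamma$. The diagonal automorphisms
in $\Gamma$ form a normal Hall subgroup of $\Gamma_0$, of order $1$, $3$ or $5$.
This subgroup is transitive on both sets, with the same point stabilisers. By the
Schur--Zassenhaus theorem we may choose $\theta_\pm$ with
$\Gamma_{\theta_+}=\Gamma_{\theta_-}$. Now \ref{compare} gives $q\le1$, or $q=4$
and $q^2\le12$. Both are false.

\subsection{Suzuki and Ree groups}
Let $L$ be ${}^2B_2(r^f)$, ${}^2G_2(r^f)$ or ${}^2F_4(r^f)$ with $f>1$, so that
$|\Out(L)|=f$. As $b$ is not principal, $p\ne r$. The blocks are known
\cite{Bu,Wa,Ma1}. A nonprincipal, nonnilpotent block contains either the
semisimple and regular characters of a Lusztig series, or the two members of a
Harish-Chandra series above a cuspidal unipotent character of ${}^2B_2$. These
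two characters have height zero and are $\Gamma$-stable. The ratio of their
degrees is a positive power of $r^f$, contrary to \ref{divide}.

\subsection{The remaining groups}
Now $L$ is a cover of $A_m$ with $m\ge7$, a cover of a sporadic group, the Tits
group, or an exceptional cover of a group of Lie type. Theorem \ref{main} is
known for $L$ itself \cite{MN,Gr}, so $b$ does not have (E). By \ref{divide},
$\Gamma\ne1$. Since $\Gamma$ centralises $Z(L)$, it has order $2$, except that
$|\Gamma|=4$ is possible for $L=2.L_3(4)$.

For $L=2.L_3(4)$ we have $p\in\{3,5,7\}$, and $b$ contains all faithful
characters of $p'$-degree. These include one of degree $64$ and one of degree
$28$ or $36$, contrary to \ref{divide}. So assume that $|\Gamma|=2$.

\step{Odd $p$.} All height zero characters are admissible. By \ref{compare}, the
$\Gamma$-stable ones have a common degree $x$, the others have a common degree
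$y$, and $y\le x$. As (E) fails, both kinds occur, and \ref{divide} gives $x=2y$.
Extending a $\Gamma$-stable character produces a group $\tilde L=L.2$ which
induces $A$ and centralises $Z(L)$. The block $\tilde b$ of $\tilde L$ over $b$
has (E).

If a defect group $D$ of $b$ is abelian, then $\tilde b$ is nilpotent by
\cite{KM1} and \ref{known}(i). This contradicts \ref{cover}. So $D$ is
nonabelian, and \ref{sym} excludes the alternating groups. We claim that $D$ is a
Sylow subgroup and that $C_L(D)=Z(D)\times Z(L)$. If $|L|_p=p^3$, the first
assertion is clear and the second is in \cite{At}. Otherwise $L/Z(L)$ is $HN$
with $p=5$, or $p=3$ and it is one of
\[ J_3,\ McL,\ Suz,\ HN,\ Fi_{22},\ Fi_{24}',\ U_6(2),\ O_8^+(2),\ F_4(2),\
   {}^2E_6(2). \]
In these groups, let $u$ be an element of order $p$ lying in the derived subgroup
of its centraliser $C$. Then either $F^*(C)$ is a $p$-group, or $C=3.U_4(3)$ in
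$Suz$. In both cases, every block of $C_L(u)$ with nonabelian defect groups has
maximal defect. Taking $u\in D'\cap Z(D)$ shows that $D$ is a Sylow subgroup of
$C_L(u)$. So $D$ contains the centre of any Sylow subgroup $T\ge D$. Taking
$u\in T'\cap Z(T)$ now proves the claim.

Thus $b$ contains all characters of $p'$-degree over $\zeta$. As $b$ is not
principal, $Z(L)\neq1$. The possibilities are listed below, with $p=5$ for $2.HS$
and $p=3$ otherwise.
\[
\begin{array}{c|ccccc}
L&2.M_{12}&2.J_2&2.HS&2.Suz&2.Fi_{22}\\
z&10&14&56&220&352\\\hline
L&2.U_6(2)&2.O_8^+(2)&2.G_2(4)&2.F_4(2)&2.{}^2E_6(2)\\
z&56&8&104&52&2432
\end{array}
\]
In each case $L$ has a faithful irreducible character of the $p'$-degree $z$, and
none of degree $2z$ or $z/2$. This contradicts $x=2y$.

\step{The prime $2$.} The admissible characters are the $\Gamma$-stable members
of $\Irr_0(b)$. They have equal $2$-parts, hence equal degrees by \ref{divide}.
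If $L=A_m$, the block of $S_m$ over $b$ therefore has (E). By \ref{sym}, $b$ has
defect zero, which is false.

The Tits group has no nonprincipal $2$-block of positive defect. The groups
$3.A_6$, $3_1.U_4(3)$ and $3_2.U_4(3)$ have only one $2$-block of positive defect
over $\zeta$. It contains a unique character of each of the degrees $9$ and $15$
in the first case, and $729$ and $945$ in the other two. These characters are
admissible, a contradiction.

There remain the sporadic simple groups with $|\Out(L)|=2$. By Landrock
\cite{La}, a defect group $D$ of the nonprincipal, nonnilpotent block $b$ is a
Klein four group, dihedral or semidihedral. So
$\Irr_0(b)=\{\theta_1,\dots,\theta_4\}$, and $b$ has two or three simple modules
\cite{Er}. As (E) fails, $\Gamma$ fixes exactly two of the $\theta_i$, say
$\theta_1$ and $\theta_2$.

If there are three simple modules, the $\theta_i^\circ$ satisfy a unique linear
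relation $\sum\delta_i\theta_i^\circ=0$ up to scalars, and $\delta_i=\pm1$
\cite{Er}. Invariance under $\Gamma$ gives $\delta_3=\delta_4$. Since
$\theta_1(1)=\theta_2(1)$ and $\theta_3(1)=\theta_4(1)$, all four degrees are
equal, a contradiction.

If there are two simple modules, the hyperfocal subgroup has index $2$ in $D$.
The block of $\Aut(L)$ over $b$ has the same hyperfocal subgroup. So its focal
subgroup has index $4$ in a defect group. This block has exactly four height zero
characters, so it is nilpotent by \cite[Theorem 1.1]{KLN}. Hence $b$ is
nilpotent.

This last contradiction shows that there is no counterexample, and
Theorem \ref{main} is proved. \qed

\section{An Example}\label{exsec}

The following example shows why the theorem for quasi-simple groups does not
suffice in \S\ref{proofsec}, and why \ref{cover} is needed.

\begin{Example}
Let $p=3$ and $L=\SL_2(5)$. The faithful irreducible characters of $L$ have
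degrees $2,2,4,6$. The first three form a block $b$ with defect group $C_3$ and
two simple modules, so $b$ is not nilpotent. In a double cover $L.2$ of $S_5$,
the two characters of degree $2$ fuse and the character of degree $4$ extends.
The block covering $b$ therefore has degrees $4,4,4$, and it is nilpotent. Thus
neither (E) nor nilpotency passes to normal subgroups. The degrees in $b$ are
also compatible with the conclusions of \ref{divide} and \ref{compare}.
\end{Example}

\end{document}
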